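\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathsf M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\om}{\omega}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Symplectic configurations and exotic symplectic tori}
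\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that symplectic structures on tori are not unique. For $n=23$, and for every sufficiently large odd $n$, at least one of the standard smooth tori $T^{2n}$ and $T^{2n+2}$ carries a symplectic form which is not diffeomorphic to any form with constant coefficients.

The examples are total spaces of symplectic configurations whose base and fiber are tori. They are built from commutators of two families of maps. One family twists a subcritical isotropic plane, and the other comes from exotic spheres of odd order. The detecting invariant is a secondary Hirzebruch class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Motivation}

Every symplectic form on the torus $T^{2n}=\R^{2n}/\Z^{2n}$ is cohomologous to a form with constant coefficients. Whether it is also diffeomorphic to one is a basic case of the uniqueness problem for symplectic structures \cite{Sal,HT}. The classical examples of non-uniqueness on other manifolds, due to McDuff \cite{McD} and Ruan \cite{Ruan}, are distinguished by holomorphic spheres, and a torus contains none. This paper shows that uniqueness fails for tori of high dimension.

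Our starting point is the notion of a \emph{symplectic configuration}, introduced by Gal and K\c edra \cite{GK}. Configurations are exactly the symplectic fibrations which have a closed connection two--form. Over a closed symplectic base, Thurston's theorem makes the total space symplectic. So families of symplectomorphisms of a torus produce closed symplectic manifolds, and one can ask whether the family leaves a trace in the total space.

We construct a family of compactly supported symplectomorphisms of a ball, parametrized by a sphere, together with a null-homotopy of its $N$-th multiple. The family gives a configuration $X$ which is diffeomorphic to $T^{2n}$. The null-homotopy identifies an $N$-fold cover of $X$ with a linear torus. Suppose that $X$ itself is a linear torus. Then the cover has been linearized in two ways, and the two differ by a symplectomorphism $\Phi$. A characteristic number of $\Phi$ turns out to be nonzero, because it is nonzero modulo $N$. The mapping torus of $\Phi$ then yields an exotic form on $T^{2n+2}$. The argument does not decide which of the two tori is exotic.

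Several of the ideas have earlier sources. Hajduk and Tralle \cite{HT} proposed to look for exotic symplectic tori among mapping tori. Commutators of maps with transverse supports are the plumbing pairings of Milnor, Munkres and Novikov, studied in families by Antonelli, Burghelea and Kahn \cite{ABK}. Casals, Keating and Smith \cite{CKS} found a symplectic version of such a pairing for a non-standard symplectic form on the ball. Dimitroglou Rizell and Evans \cite{DRE} used commutators of cotangent lifts with Dehn twists. Topologically trivial vector bundles over Moore spaces were found by Milnor \cite{Mil}, and the derivative of diffeomorphisms of discs is studied in \cite{CSS}. The invariant we use is a relative of Milnor's invariant of exotic spheres.

\subsection*{Organization of the paper}
Section \ref{S:results} contains the definitions and statements. There the main theorem is reduced to three results whose proofs are postponed.

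Section \ref{S:top} defines the secondary class and collects the input from differential topology.

Section \ref{S:geom} constructs the family of symplectomorphisms and computes its invariant.

Section \ref{S:tori} constructs the two configurations over tori.

\section{Preliminaries and statements of results}\label{S:results}

\subsection{Exotic forms}
Throughout, $T^q$ has its standard smooth structure. A \emph{linear torus} is a torus with a symplectic form with constant coefficients.

\begin{definition}
A symplectic form on $T^{2n}$ is \emph{exotic} if it is not the pull-back of a linear form by a diffeomorphism. It is \emph{formally exotic} if it cannot even be joined to such a pull-back by a path of nondegenerate two--forms.
\end{definition}

\begin{theorem}\label{T:main}
Let $n=23$, or let $n$ be a sufficiently large odd integer. Then at least one of the following holds.
\begin{enumerate}
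\item $T^{2n}$ carries an exotic symplectic form, which becomes diffeomorphic to a linear form on a finite cover.
\item $T^{2n+2}$ carries a formally exotic symplectic form.
\end{enumerate}
In both cases the exotic torus is the total space of a symplectic configuration over a torus whose fiber is a linear torus.
\end{theorem}

\begin{corollary}
Exotic symplectic forms exist on infinitely many tori, including at least one of $T^{46}$ and $T^{48}$.\qed
\end{corollary}

\subsection{Admissible dimensions}
Let $B_{2k}$ be the Bernoulli numbers and put
$$
\beta_k=2^{2k+1}(2^{2k-1}-1)\frac{B_{2k}}{2k},
\qquad\text{so that}\qquad
\log\frac{x}{\tanh x}=\sum_{k\ge1}\beta_k\frac{x^{2k}}{(2k)!}.
$$
If $p>2k+1$ is a prime, then $B_{2k}/2k$ is $p$-integral. We write $v_p$ for the $p$-adic valuation.

\begin{definition}
An odd number $n=2l-1$ is \emph{admissible} if there are an integer $i\ge6$ and a prime $p>n+2$ such that
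$$
4i\le n+1\le 6i-6\qquad\text{and}\qquad v_p(\beta_i)>v_p(\beta_l).
$$
\end{definition}

\begin{lemma}\label{L:admissible}
The number $23$ and all sufficiently large odd numbers are admissible.
\end{lemma}

\begin{proof}
For $n=23$ take $i=6$ and $p=89$. This prime divides $2^{11}-1$. It divides neither $2^{23}-1$ nor the numerator of $B_{24}=-236364091/2730$.

For large $n$ consider the primes $q\equiv1 \pmod 3$ with $(n+4)/3\le q\le(n-1)/2$. There are at least $cn/\log n$ of them, for some constant $c>0$, and $i=(q+1)/2$ satisfies $4i\le n+1\le6i-6$. A prime factor of $2^q-1$ is congruent to $1$ modulo $2q$, and $2q+1$ is divisible by $3$. So every such factor is at least $4q+1>n+2$.

The numbers $2^q-1$ are pairwise coprime. If $n$ is not admissible, their product therefore divides the numerator of $\beta_l$. The logarithm of the product is at least $c'n^2/\log n$, while that of the numerator is $O(n\log n)$. This is impossible for large $n$.
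\end{proof}

From now on we fix an admissible $n=2l-1$, with $i$ and $p$ as in the definition. We put
$$
j=n+1-2i,\qquad m=4i-5,\qquad s=m+1,\qquad r=n-s,\qquad N=p^{v_p(\beta_i)}.
$$
Thus $m\ge19$ is odd, $2i\le j<m$, and $r=j-2i+3\ge3$. Cohomology has coefficients in $R=\Z_{(p)}$ unless stated otherwise. We write $\M^q=S^{q-1}\cup_Ne^q$ for the Moore space, so that $H^q(\M^q)=R/N$.

\subsection{A secondary characteristic class}\label{SS:secondary}
Let $\cF$ be the homotopy fiber of $BU(n)\to B\Top$. A map $\tau\colon Y\to\cF$ is a complex, or equivalently symplectic, vector bundle of complex rank $n$, together with a stable trivialization of the underlying topological Euclidean bundle. If the Chern classes of $\tau$ vanish in $H^*(Y)$, we define in Section \ref{SS:xi} a class
$$
\xi(\tau)\in H^{2n+1}(Y).
$$
It depends only on the homotopy class of $\tau$ and is natural in $Y$.

A based map $\phi\colon Y\to\Symp_c(\R^{2s})$ defines a bundle over $\Sigma Y$ with fiber $\R^{2s}$, trivialized near infinity. The Alexander trick trivializes this bundle topologically. Its vertical tangent bundle, with $\C^r$ added, therefore gives a map
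$$
\tau_\phi\colon\Sigma^{2s+1}Y\to\cF.
$$
For $Y=\M^{2r}$ the source is $\M^{2n+1}$, so the Chern classes vanish. Recall also the Gromoll homomorphism $\pi_k\Diff_c(\R^q)\to\Theta_{q+k+1}$ to the group of homotopy spheres. The next theorem is proved in Section \ref{SS:moore}.

\begin{theorem}\label{T:moore}
There is a based map $\phi\colon\M^{2r}\to\Symp_c(\R^{2s})$ such that
\begin{enumerate}
\item $\xi(\tau_\phi)\ne0$ in $H^{2n+1}(\M^{2n+1})=R/N$;
\item the restriction of $\phi$ to $S^{2r-1}$ has trivial image in $\Theta_{2n}$.
\end{enumerate}
\end{theorem}

\subsection{Configurations over tori}
Let $Y$ be the mapping torus of a symplectomorphism of a $2n$-dimensional linear torus. A homeomorphism $Y\to T^{2n+1}$ gives a stable topological trivialization of the vertical tangent bundle, and hence a map $\tau_Y\colon Y\to\cF$. We call $Y$ \emph{essential} if there is such a homeomorphism for which either some Chern class of $\tau_Y$ is nonzero, or they all vanish and $\xi(\tau_Y)\neq0$. The following two theorems are proved in Sections \ref{SS:X} and \ref{SS:Z}.

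\begin{theorem}\label{T:X}
There is a symplectic configuration $T^{2s}\to X\to T^{2r}$, with linear fiber and symplectic total space, such that
\begin{enumerate}
\item $X$ is diffeomorphic to $T^{2n}$;
\item an $N$-fold cover of $X$ is symplectomorphic to a linear torus;
\item if $X$ is symplectomorphic to a linear torus, then an essential mapping torus exists.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:Z}
If $Y$ is an essential mapping torus, then a finite cover of the symplectic manifold $Y\times S^1$ is diffeomorphic to $T^{2n+2}$, and its symplectic form is formally exotic.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
By Lemma \ref{L:admissible}, $n$ is admissible. If the manifold $X$ of Theorem \ref{T:X} is not symplectomorphic to a linear torus, then (1) holds. Otherwise Theorem \ref{T:Z} gives (2). Every finite cover of $Y\times S^1$ is a configuration over $T^2$ with linear fiber.
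\end{proof}

\section{The topology of Euclidean bundles}\label{S:top}

\subsection{Hirzebruch classes at a large prime}
Let $L$ be the total Hirzebruch class in $H^*(B\Top;\Q)\cong H^*(BO;\Q)$, and let $\ell_k$ be the component of $\log L$ in degree $4k$. On complex vector bundles we have $\ell_k=\beta_k\ch_{2k}$.

\begin{lemma}\label{L:hirzebruch}
For $k\le l$ the class $\ell_k$ lifts to $H^{4k}(B\Top;R)$. It induces an isomorphism $\pi_{4k}(B\Top)\otimes R\cong R$. The remaining groups $\pi_q(B\Top)\otimes R$ with $q\le4l+1$ vanish. Consequently, for $q\le 4l$,
$$
\pi_q(\Top/O)\otimes R\cong
\begin{cases}R/\beta_k&\text{if }q=4k-1,\\0&\text{otherwise.}\end{cases}
$$
\end{lemma}

\begin{proof}
We have $p\ge2l+3$, so $4l+2<2p-2$. By Serre's theorem, $\pi_q(BG)\otimes R=0$ for $q<2p-2$, where $BG$ classifies stable spherical fibrations. So in our range of degrees $G/\Top\to B\Top$ is a $p$-local equivalence.

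Sullivan's equivalence $G/\Top[\frac12]\simeq BO[\frac12]$ identifies the components of $L$ with those of the Pontryagin character, up to powers of two and a choice between the universal bundle and its inverse \cite[Chapter 4]{MM}. In degree $4k\le4l$ the Pontryagin character is defined over $R$ and detects $\pi_{4k}(BO)\otimes R$. The polynomial expressing $\ell_k$ through the components of $L$ also has coefficients in $R$. This proves the statements about $B\Top$.

On a generator of $\pi_{4k}(BO)$ the class $\ell_k$ takes the value $\pm\beta_k$, up to a power of two. The last statement now follows from the exact homotopy sequence.
\end{proof}

\subsection{The definition of $\xi$}\label{SS:xi}
Fix a lift $\ell\in H^{4l}(B\Top)$ of $\ell_l$. Its restriction to $BU(n)$ is a polynomial $P(c_1,\dots,c_n)=\beta_l\ch_{2l}$. Since $2l>n$, this polynomial has no linear term.

Let $Y$ be a connected finite complex and let $\tau\colon Y\to\cF$ have vanishing Chern classes. Let $C$ be the mapping cone of $Y\to BU(n)$. There is an exact sequence
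$$
0\to H^{2n+1}(Y)\stackrel{\delta}\to H^{2n+2}(C)\to H^{2n+2}(BU(n)).
$$
The trivialization extends $BU(n)\to B\Top$ over $C$, so $\ell$ defines a class $\bar\ell\in H^{2n+2}(C)$.

Each $c_k$ extends to a class $\bar c_k\in H^{2k}(C)$. Two extensions differ by a class coming from $\Sigma Y$, and such a class has zero product with every class of positive degree on $C$. So $P(\bar c_1,\dots,\bar c_n)$ does not depend on the extensions. We define $\xi(\tau)$ by
$$
\delta\,\xi(\tau)=\bar\ell-P(\bar c_1,\dots,\bar c_n).
$$
Homotopy invariance and naturality are clear. In particular, $\xi$ vanishes on constant maps.

\subsection{Relative Samelson products}\label{SS:samelson}
We use for $\Top(q)$ the simplicial group of germs at the origin of homeomorphisms of $(\R^q,0)$. A map into it means a continuous family of germs, in the sense of microbundles. By Kister's theorem \cite{Kis}, it is weakly equivalent to $\Homeo(\R^q)$. Write $\Sp=\Sp(2s,\R)\simeq U(s)$.

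Let $\cH$ be the group of paths $\eta_t\in\Top(2s)$, $t\in[0,1]$, with $\eta_0\in\Sp$ and $\eta_1=1$. A based map $\eta\colon Y\to\cH$ determines a map $\hat\eta\colon\Sigma Y\to\cF$. It is the bundle with clutching function $\eta_0$, with $\C^r$ added, trivialized by the path $\eta_t$. By the Chern classes of a based map into $\Sp$ we mean those of the bundle over the suspension.

\begin{lemma}\label{L:samelson}
Let $\alpha\colon S^{2j-1}\to\Sp$ and $\eta\colon\M^{4i-1}\to\cH$ be based maps. Define $\theta\colon S^{2j-1}\wedge\M^{4i-1}\to\cH$ by $\theta_t=\alpha\,\eta_t\,\alpha^{-1}\eta_t^{-1}$. Then
$$
\xi(\hat\theta)=\pm\frac{\beta_l}{(2l-1)!}\,c_j(\alpha)\,c_{2i}(\eta_0)\in R/N .
$$
\end{lemma}

\begin{proof}
Put $Y=\Sigma(S^{2j-1}\wedge\M^{4i-1})=\M^{2n+1}$. The product $Q=S^{2j}\times\M^{4i}$ is the mapping cone of the universal Whitehead product $Y\to S^{2j}\vee\M^{4i}$. The maps $\alpha$ and $\eta_0$ define a bundle over the wedge. Its pull-back to $Y$ is, up to the usual sign, the bundle whose clutching function is the commutator $\theta_0$. So we obtain a map of mapping cones $\kappa\colon Q\to C$, and $\kappa^*\delta$ is an isomorphism onto $H^{2n+2}(Q)$.

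The composite $Q\to C\to B\Top$ is the extension of the map on the wedge determined by the null-homotopy $\theta_t$. Replace $\eta_t$ by $\eta_{\lambda+(1-\lambda)t}$ and let $\lambda$ go from $0$ to $1$. This deforms the composite to the one associated with $\eta=1$, which factors through the projection $Q\to S^{2j}$. Hence $\kappa^*\bar\ell=0$.

In degrees at most $2n$, a class on $Q$ is determined by its restriction to the wedge. So the total class $1+\sum\bar c_k$ pulls back to $1+c_j(\alpha)+c_{2i}(\eta_0)$. Now use the identity
$$
\log\Big(1+\sum c_k\Big)=\sum(-1)^{k-1}(k-1)!\,\ch_k .
$$
It shows that $\kappa^*P(\bar c)=\beta_l\,c_j(\alpha)c_{2i}(\eta_0)/(2l-1)!$.
\end{proof}

\subsection{Diffeomorphisms of finite order}
We need one result from pseudoisotopy theory. Burghelea and Lashof \cite{BL} proved that, after inverting two and in the concordance stable range, the map from diffeomorphisms to block diffeomorphisms splits (see also \cite{WW}). Together with Igusa's estimate of that range \cite{Igu}, this gives the following.

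\begin{theorem}[Burghelea--Lashof]\label{T:BL}
For $m\ge19$, the Gromoll homomorphism $\pi_3\Diff_c(\R^m)\to\Theta_{m+4}$ is split surjective after inverting two.
\end{theorem}

\begin{lemma}\label{L:psi}
There is a based map $\psi\colon\M^4\to\Diff_c(\R^m)$ whose derivative
$$
d\psi\colon\M^4\wedge S^m=\M^{4i-1}\to GL(m,\R)
$$
has the following properties.
\begin{enumerate}
\item The class $c_{2i}(d\psi\otimes\C)$ generates $R/N$.
\item The map $d\psi$ is null-homotopic in $\Homeo(\R^m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{L:hirzebruch}, the $p$-primary part of $\Theta_{4i-1}=\pi_{4i-1}(\Top/O)$ is cyclic of order $N$. Theorem \ref{T:BL} lifts a generator to an element of order $N$ in $\pi_3\Diff_c(\R^m)$. Extend this element to a map $\psi$ on $\M^4$.

The Alexander trick contracts $\psi$ through compactly supported homeomorphisms. Passing to germs, and using Kister's theorem, we get (2).

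The same contraction lifts the stable vector bundle with clutching function $d\psi$ to a map $\M^{4i}\to\Top/O$. On the bottom cell this lift is the Gromoll image of $\psi$, up to sign (see \cite[Section 2]{CSS}). Consider the exact sequence
$$
[\M^{4i},\Top/O]\to[\M^{4i},BO]\to[\M^{4i},B\Top].
$$
By Lemma \ref{L:hirzebruch} all three groups are cyclic of order $N$, and our lift generates the first. The second map is multiplication by $\beta_i$ up to a unit, so it is zero. Therefore $d\psi$ generates $[\M^{4i},BO]=\pi_{4i}(BO)/N$.

On the complexification of a generator of $\pi_{4i}(BO)$, the class $c_{2i}$ equals $\pm(2i-1)!$ or twice that. This is a unit in $R$, which proves (1).
\end{proof}

\section{The geometry of commutators}\label{S:geom}

We write points of $\R^{2s}$ as $(x,y,z)\in\R^m\times\R^m\times\C$, with $\om=d\langle y,dx\rangle+\om_\C$. Put $w=(x,z)\in\R^d$, where $d=m+2$. The plane $F=\{w=0\}$ is isotropic and subcritical, and the plane $\{y=0\}$ is coisotropic. The tube around $F$ is
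$$
U_\epsilon=\{|w|\le\epsilon\}.
$$
We construct a family $g$ which twists $F$, and a family $f$ which is supported near $F$.

\subsection{Gromov's h-principle}
Consider embeddings $D^m\to\R^{2s}$ which agree near the boundary with a given isotropic embedding. A \emph{formal isotropic embedding} is such an embedding $e$, together with a homotopy of monomorphisms from $de$ to an isotropic monomorphism. The homotopy is required to be constant near the boundary. The following is the h-principle for subcritical isotropic embeddings, in its parametric, relative and $C^0$-dense form; see \cite[Section 3.4.2]{Gro} and \cite[Theorem 12.4.1]{EM}.

\begin{theorem}[Gromov]\label{T:gromov}
For $3\le m<s$, the inclusion of isotropic embeddings into formal isotropic embeddings is a weak homotopy equivalence. The deformation of a compact family may be chosen $C^0$-small on the underlying embeddings.
\end{theorem}

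Put $a=2j-1-m=2r-2$. We call data depending on $(b,y)\in D^a\times\R^m$ \emph{standard at the ends} if they are the identity, or the inclusion, when $b\in\partial D^a$ and when $|y|$ is large. Maps which are standard at the ends are based maps on $S^{a+m}=S^{2j-1}$.

\begin{lemma}\label{L:g}
There are $\epsilon_0>0$ and a family $g_b\in\Symp_c(\R^{2s})$, $b\in D^a$, with the following properties.
\begin{enumerate}
\item $g_b$ is the identity on $U_{\epsilon_0}$ for $b\in\partial D^a$.
\item The map $\alpha\colon S^{2j-1}\to\Sp$ given by $dg_b$ along $F$ has $c_j(\alpha)$ prime to $p$.
\item The family $g_b|_{U_{\epsilon_0}}$ is isotopic, through families of embeddings which are standard at the ends, to a family
$$
(w,y)\mapsto(\rho(b,y)w,\,y),\qquad\rho\colon S^{2j-1}\to SO(d).
$$
\item The map $\rho$ is null-homotopic as a based map into $(\Map_*(S^d,S^d),\id)$.
\end{enumerate}
\end{lemma}

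\begin{proof}
The space of $m$-frames in $\R^{2s}$ is $SO(2s)/SO(d)$. Since $d$ is odd, $SO(2s-1)/SO(d)$ is $2d$-connected after inverting two. Also $2j-1<2s-1<2d$. So $\pi_{2j-1}(SO(2s)/SO(d))$ is a finite $2$-group.

A generator of $\pi_{2j-1}(\Sp)$ has $c_j=\pm(j-1)!$. Multiplying it by a power of two, we get a map $\alpha'\colon D^a\times F\to\Sp$ with $c_j(\alpha')$ prime to $p$, such that $\alpha'|_{TF}$ is homotopic to the inclusion through monomorphisms. We take the map and the homotopy to be standard for $b$ near $\partial D^a$ and for $|y|\ge1$.

This makes the constant family of inclusions of the disc $\{|y|\le2\}\subset F$ a family of formal isotropic embeddings. Theorem \ref{T:gromov} deforms it to a family of isotropic embeddings. The deformation is $C^0$-small, so these extend by the inclusion to embeddings $e_b\colon F\to\R^{2s}$. The family $e_b$ is smoothly isotopic to the constant family, and $de_b$ is homotopic to $\alpha'|_{TF}$ through isotropic monomorphisms. The group $\Sp$ fibers over the space of isotropic $m$-frames. So $\alpha'$ is homotopic to a map $\alpha$ with $\alpha|_{TF}=de_b$. All these objects are standard at the ends.

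The map $(w,y)\mapsto e_b(y)+\alpha(b,y)w$ is an embedding near $F$, and its derivative along $F$ is $\alpha$. Apply Moser's argument, with primitives obtained by integrating radially in $w$. It corrects this map to a symplectic embedding of a thin open tube, with the same derivative along $F$ and still standard at the ends. We keep the name $e_b$.

Fix $b_0\in\partial D^a$ and consider the path $e_{(1-t)b_0+tb}$. It is generated by a symplectic vector field on a contractible set, and this field vanishes on the connected end of the tube where $|y|$ is large. Take the Hamiltonian which vanishes on that end, and cut it off in $|w|$. The time-one map $g_b$ is compactly supported and agrees with $e_b$ on a thinner tube $U_{\epsilon_0}$. This gives (1) and (2).

The family $e_b|_F$ is smoothly isotopic to the constant family. So (3) follows, after decreasing $\epsilon_0$, from isotopy extension and the uniqueness of tubular neighborhoods with parameters.

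Finally, $\pi_{2j-1}\Map_*(S^d,S^d)=\pi_{2j-1+d}(S^d)$ is finite, because $d$ is odd. It has no $p$-torsion, because $2j-1<2p-3$. Precomposing the family with a self-map of $(D^a,\partial D^a)$ of a suitable degree prime to $p$ gives (4).
\end{proof}

\subsection{Extending diffeomorphisms of the coisotropic plane}
Write $\M^4=\M^2\wedge S^2$. We regard the map $\psi$ of Lemma \ref{L:psi} as a family $\psi_{u,z}\in\Diff_c(\R^m)$, continuous in $u\in\M^2$ and smooth in $z\in\C$. We may assume that $\psi_{u,z}(x)=x$ for $|w|\ge1/2$.

\begin{lemma}\label{L:f}
There are $\delta>0$ and a based family $f_u$, $u\in\M^2$, of diffeomorphisms of $\R^{2s}$ supported in $U_1$, with the following properties.
\begin{enumerate}
\item $f_u$ is symplectic on $\{|y|\le\delta\}$.
\item The map $\M^2\wedge S^d\to\Sp$ given by $df_u$ along $\{y=0\}$ is homotopic to $d\psi\otimes\C$.
\item The family $f_u$ is null-homotopic through based families of homeomorphisms supported in $U_1$.
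\end{enumerate}
\end{lemma}

\begin{proof}
Start with the fiberwise cotangent lift
$$
\Lambda_u(x,y,z)=\big(\psi_{u,z}(x),\ (d_x\psi_{u,z})^{-T}y,\ z\big).
$$
We have $\Lambda_u^*\om=\om+d\langle y,\vartheta_u\rangle$. Here $\vartheta_u=(d_x\psi)^{-1}d_z\psi$ is a compactly supported $\R^m$-valued one--form on $\R^d$ which involves only the differentials of $z$.

Put $\om_t=\om+t\,d\langle y,\vartheta_u\rangle$. Along $\{y=0\}$ this form equals
$$
\sum_k dy_k\wedge(dx+t\vartheta_u)_k+\om_\C,
$$
which is nondegenerate. So $\om_t$ is nondegenerate for small $|y|$. There we define $X_t$ by $\iota_{X_t}\om_t=-\langle y,\vartheta_u\rangle$. This field vanishes on $\{y=0\}$ and for $|w|\ge1/2$. Cut it off in $|y|$ and let $\nu_{u,t}$ be its flow. Then $f_u=\Lambda_u\circ\nu_{u,1}$ satisfies (1).

Along $\{y=0\}$ the derivative of $f_u$ preserves this coisotropic plane. It acts by $d_x\psi$ on the kernel $\R^m$ of $\om$ on the plane, and trivially on the quotient $\C$. The group of symplectic matrices which preserve the plane and act trivially on the quotient deformation retracts onto $GL(m,\R)$. On $O(m)$, the inclusion into $\Sp$ is complexification. This proves (2).

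For (3), the flow $\nu_{u,t}$ deforms $f_u$ to $\Lambda_u$. The map $\Lambda_u$ has the form $(w,y)\mapsto(h_u(w),A_u(w)y)$. Here $h_u$ is a compactly supported homeomorphism of $\R^d$, and $A_u\colon\R^d\to\Homeo(\R^m)$ has compact support. We can deform the two separately. The Alexander trick contracts $h$. The family $A=(d\psi)^{-T}$ is homotopic to $d\psi$ in $GL(m,\R)$, so it is null-homotopic by Lemma \ref{L:psi}(2).
\end{proof}

\subsection{Formal symplectomorphisms}\label{SS:formal}
For a homeomorphism $h$ of $\R^{2s}$ and a point $v$, let $D_vh\in\Top(2s)$ be the germ of $v'\mapsto h(v+v')-h(v)$. A \emph{formal symplectomorphism} is a pair $(h,\gamma)$, where $\gamma_t(v)\in\Top(2s)$ is a family of germs with
$$
\gamma_0(v)\in\Sp,\qquad\gamma_1(v)=D_vh .
$$
These pairs form a group under the product
$$
(h,\gamma)(h',\gamma')=\big(hh',\ \gamma_t(h'(v))\,\gamma'_t(v)\big).
$$
The support of a pair is the closure of the set of points where $h$ or $\gamma$ is nontrivial. Pairs with disjoint supports commute.

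A symplectomorphism $h$ defines a pair by
$$
\gamma_t(v)(v')=\frac{h(v+tv')-h(v)}{t},\qquad\gamma_0(v)=d_vh .
$$
This assignment is a homomorphism. We call a pair \emph{genuine} on an open set if it has this form there.

A deformation of $h$ lifts to a deformation of $(h,\gamma)$: append the resulting path of germs $D_vh$ to $\gamma$. The lift does not change $\gamma_0$ and respects supports. Pairs with $h=\id$ are simply maps $\R^{2s}\to\cH$.

Now take a based family of compactly supported pairs, parametrized by $Y$. Contract the underlying homeomorphisms and lift the contraction. The result is a map
$$
\theta\colon Y\wedge S^{2s}\to\cH .
$$
Since $\Homeo_c(\R^{2s})$ is contractible, the homotopy class of $\theta$ does not depend on the contraction. It is therefore a homotopy invariant of the family. For a family $\phi$ of symplectomorphisms, $\hat\theta$ is the map $\tau_\phi$ of Section \ref{SS:secondary}.

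\subsection{Proof of Theorem \ref{T:moore}}\label{SS:moore}

\emph{Step 1: rescaling.} On $\{|y|\le\delta\}$ the map $f_u$ defines a genuine pair. Choose a retraction of $\R^m\times[0,1]$ onto
$$
\big(\{|y|\le\delta\}\times[0,1]\big)\cup\big(\R^m\times\{1\}\big)
$$
which maps $\R^m\times\{0\}$ into $\{|y|\le\delta\}\times\{0\}$. Composing with it extends $\gamma$ to all $y$. We obtain formal symplectomorphisms $\mathbf f_u=(f_u,\gamma^u)$, supported in $U_1$ and genuine on $\{|y|<\delta\}$.

Fix $\epsilon<\min(\epsilon_0,1)$ and $\lambda\ge1$. The linear map
$$
S(x,y,z)=(\epsilon^2\lambda^{-1}x,\ \lambda y,\ \epsilon z)
$$
multiplies $\om$ by $\epsilon^2$. So conjugation by $S$ preserves formal symplectomorphisms, and it preserves genuine ones. After this conjugation, $\mathbf f_u$ is supported in $U_\epsilon$ and genuine on $\{|y|<\lambda\delta\}$. We take $\lambda$ so large that the latter set contains the supports of all the $g_b$. Property (2) of Lemma \ref{L:f} persists, and (3) now holds with $U_\epsilon$ in place of $U_1$.

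\smallskip
\emph{Step 2: the family.} Define
$$
\phi_{b,u}=g_b\,\mathbf f_u\,g_b^{-1}\,\mathbf f_u^{-1}.
$$
The conjugate $\mathbf f_u\,g_b^{-1}\mathbf f_u^{-1}$ depends only on the restriction of $\mathbf f_u$ to a neighborhood of the support of $g_b$, where $\mathbf f_u$ is genuine. So $\phi_{b,u}$ is a genuine, compactly supported symplectomorphism.

It is the identity when $u$ is the base point. It is also the identity for $b\in\partial D^a$, since then $g_b$ and $\mathbf f_u$ have disjoint supports. We have thus defined a map
$$
\phi\colon S^a\wedge\M^2=\M^{2r}\to\Symp_c(\R^{2s}).
$$

\smallskip
\emph{Step 3: the formal class.} Any deformation of $\mathbf f$ through based families supported in $U_\epsilon$ deforms $\phi$ through based families of compactly supported pairs. By Lemma \ref{L:f}(3) we may deform $\mathbf f_u$ to a pair $(\id,\eta^u)$. Replacing $y$ by $ty$ and letting $t$ go to zero, we may assume that $\eta^u$ depends only on $w$. So $\eta$ is a map $\M^2\wedge S^d=\M^{4i-1}\to\cH$. By Lemma \ref{L:f}(2), $\eta_0$ is homotopic to $d\psi\otimes\C$.

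Let $(g_b,\gamma^b)$ be the pair defined by $g_b$. The commutator now has the identity as its underlying homeomorphism. It is the $\cH$-valued map
$$
v\mapsto\big(\gamma^b_t\,\eta^u_t\,(\gamma^b_t)^{-1}\big)(g_b^{-1}v)\cdot\eta^u_t(v)^{-1}.
$$
Since $\eta_1=1$, we can deform $\gamma^b_t$ to the constant path $\gamma^b_0=dg_b$ without leaving $\cH$. We arrive at
$$
\theta(e,A)=(e_b)_*\big(A_b\,\eta^u A_b^{-1}\big)\cdot(\eta^u)^{-1},
\qquad e_b=g_b|_{U_{\epsilon_0}},\quad A_b=dg_b|_{U_{\epsilon_0}} .
$$
Here $(e_b)_*$ means transport by $e_b$, followed by extension by $1$.

This formula defines a based map $S^a\wedge\M^2\wedge S^{2s}\to\cH$ for any family of embeddings $e_b$ of the tube and any family of $\Sp$-valued maps $A_b$ on it, provided both are standard at the ends. It depends continuously on $(e,A)$. So we may replace $A_b(w,y)$ by $\alpha(b,y)$, and $e_b$ by the rotation in Lemma \ref{L:g}(3). The result is
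$$
(b,y,u,w)\mapsto\alpha(b,y)\;\eta^u\big(\rho(b,y)^{-1}w\big)\;\alpha(b,y)^{-1}\;\eta^u(w)^{-1}.
$$
By Lemma \ref{L:g}(4), the family $\rho^{-1}$ of self-maps of $S^d$ can be deformed to the identity. What remains is the map $\theta$ of Lemma \ref{L:samelson}.

\smallskip
\emph{Step 4: the invariant.} Lemma \ref{L:samelson} gives
$$
\xi(\tau_\phi)=\pm\frac{\beta_l}{(2l-1)!}\;c_j(\alpha)\;c_{2i}(d\psi\otimes\C).
$$
By Lemmas \ref{L:psi} and \ref{L:g}, this is a unit multiple of $\beta_l$ in $R/N$. It is nonzero because $v_p(\beta_l)<v_p(\beta_i)$. This proves (1).

By Lemma \ref{L:hirzebruch}, the finite group $\Theta_{2n}=\pi_{4l-2}(\Top/O)$ has order prime to $p$. Precomposing $\phi$ with a self-map of the factor $S^a$ of degree $|\Theta_{2n}|$ gives (2) and preserves (1).\qed

\section{Symplectic configurations over tori}\label{S:tori}

\subsection{Two facts about tori}\label{SS:facts}
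Let $q\ge5$. We use the following results of surgery and smoothing theory; see \cite[Essays IV and V]{KS} and \cite[Chapter 15A]{Wall}.
\begin{enumerate}
\item[(T1)] Two homotopic homeomorphisms from a manifold to $T^q$ are topologically pseudo-isotopic.
\item[(T2)] A smooth manifold homeomorphic to $T^q$ has a finite cover diffeomorphic to $T^q$.
\end{enumerate}

Let $X$ be a $2n$-manifold with a nondegenerate two--form. A homeomorphism $h$ from $X$ to a torus trivializes the topological tangent bundle, and so defines a map $\tau(h)\colon X\to\cF$. A pseudo-isotopy of $h$, or a path of nondegenerate forms, induces a homotopy of this map. If $h$ is a symplectomorphism onto a linear torus, then $\tau(h)$ is constant.

\subsection{Proof of Theorem \ref{T:X}}\label{SS:X}

\emph{Step 1: the fibration.} Let $(V,\om_V)$ and $(B,\sigma)$ be the standard linear tori of dimensions $2s$ and $2r$, and put $T=V\times B$. After rescaling, the family $\phi$ of Theorem \ref{T:moore} is supported in a Darboux ball in $V$. It then defines a symplectic bundle with fiber $V$ over
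$$
\Sigma\M^{2r}=S^{2r}\cup_Ne^{2r+1}.
$$

Choose a connected $N$-fold covering $q_0\colon\tilde B\to B$ and a map $B\to S^{2r}$ of degree one. Their composite has degree $N$. By Hopf's theorem, the map on $B$ extends to a map $C(q_0)\to\Sigma\M^{2r}$ from the mapping cone. We can choose it so that it sends the cone point to the base point and induces an isomorphism on $H^{2r+1}$.

Pull the bundle back to $C(q_0)$. Over $B$ we obtain a symplectic fibration $\pi\colon X\to B$, which we may take to be smooth. Over the cone we obtain a trivialization
$$
\Theta_0\colon\tilde X\to\tilde T=V\times\tilde B
$$
of the symplectic fibration $\tilde X=q_0^*X$. Let $q\colon\tilde X\to X$ be the covering map.

The Alexander trick trivializes the whole bundle over $C(q_0)$ topologically. This gives a fiber-preserving homeomorphism $h\colon X\to T$, and an isotopy from its lift $\tilde h$ to $\Theta_0$.

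The manifold $X$ is the connected sum of $T$ with the Gromoll image of $\phi|_{S^{2r-1}}$. So (1) follows from Theorem \ref{T:moore}(2).

\smallskip
\emph{Step 2: the symplectic form.} The class $h^*[\om_V]$ restricts to the symplectic class on each fiber. By Thurston's theorem \cite[Theorem 6.3]{MS}, it is represented by a closed connection form $\Omega$, and
$$
\om_X=\Omega+K\pi^*\sigma
$$
is symplectic for large $K$. In particular $X$ is a configuration \cite[Section 2]{GK}.

The forms $q^*\Omega$ and $\Theta_0^*\om_V$ are cohomologous closed connection forms on $\tilde X$. So, for large $K$, the segment from $q^*\om_X$ to $\Theta_0^*(\om_V+Kq_0^*\sigma)$ consists of cohomologous symplectic forms $\om_t$. Moser's theorem gives an isotopy $\nu_t$ with $\nu_t^*\om_t=q^*\om_X$. Then $\Theta=\Theta_0\circ\nu_1$ is a symplectomorphism from $\tilde X$ to the linear torus $\tilde T$. This proves (2).

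\smallskip
\emph{Step 3: the class modulo $N$.} The isotopy from $\tilde h$ through $\Theta_0$ to $\Theta$ gives a null-homotopy of $\tau(\tilde h)=\tau(h)\circ q$. It therefore extends $\tau(h)$ to a map
$$
\bar\tau\colon C(q)\to\cF .
$$
We claim that $\xi(\bar\tau)$ is defined and nonzero.

The Moser isotopy induces the same null-homotopy as the path of forms $\om_t$, up to precomposition with $\nu_t$. This precomposition can be removed by a homotopy. For large $K$, each $\om_t$ splits the tangent bundle symplectically into the vertical bundle and a horizontal one. The latter is identified with the trivial bundle $\pi^*TB$, canonically up to homotopy.

So $\bar\tau$ is given by the vertical tangent bundle of the bundle over $C(q_0)$, with its Alexander trivialization and with $\C^r$ added. Outside the Darboux ball these data are trivial. Hence $\bar\tau$ is homotopic to the composite
$$
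C(q)\longrightarrow S^{2s}\wedge\Sigma\M^{2r}=\M^{2n+1}\stackrel{\tau_\phi}\longrightarrow\cF ,
$$
where the first map collapses the complement of the ball in each fiber. That map induces an isomorphism on $H^{2n+1}\cong R/N$. The claim now follows from Theorem \ref{T:moore}(1).

\smallskip
\emph{Step 4: the mapping torus.} Suppose that $\Psi\colon X\to T$ is a symplectomorphism onto $T$ with some linear form. Composing with a linear automorphism, we may assume that $\Psi$ is homotopic to $h$. The linear form is then $\om_V+K\sigma$, since it has the same cohomology class.

By (T1) there is a pseudo-isotopy from $\Psi$ to $h$. Lift it to a pseudo-isotopy from a symplectomorphism $\tilde\Psi\colon\tilde X\to\tilde T$ to $\tilde h$. Follow it by the isotopy from $\tilde h$ to $\Theta$. We obtain a homeomorphism
$$
\tilde X\times[0,1]\to\tilde T\times[0,1]
$$
which equals $\tilde\Psi$ at one end and $\Theta$ at the other.

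Put $\Phi=\tilde\Psi^{-1}\Theta$. This is a symplectomorphism of $\tilde X\cong\tilde T$, homotopic to the identity. The homeomorphism above descends to a homeomorphism from the mapping torus $Y$ of $\Phi$ to $\tilde T\times S^1$. We show that $Y$ is essential.

The map $\tau_Y$ is the concatenation of two null-homotopies of $\tau(\tilde h)$. It is constant on the fiber over the base point, so it factors through a map
$$
\tau'\colon Y'\to\cF,\qquad Y'=\big(\tilde X\times[0,1]\big)\big/\big(\tilde X\times\{0,1\}\big).
$$
The first of the two null-homotopies is pulled back from a null-homotopy of $\tau(h)$ on $X$. The second one defines $\bar\tau$. Therefore $\bar\tau$ is homotopic to the composite
$$
C(q)\to Y'\stackrel{\tau'}\to\cF,
$$
where the first map collapses $X$ and the cone point.

If some Chern class of $\tau_Y$ is nonzero, we are done. Suppose they all vanish. Since $\Phi$ acts trivially on cohomology, $H^*(Y')\to H^*(Y)$ is injective. So the Chern classes of $\tau'$ vanish, and $\xi(\tau')$ is defined. It pulls back to $\xi(\bar\tau)\neq0$, so it is nonzero. By injectivity again, $\xi(\tau_Y)\ne0$. This proves (3).\qed

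\subsection{Proof of Theorem \ref{T:Z}}\label{SS:Z}
A connected finite covering of $Y$ is again the mapping torus of a symplectomorphism of a linear torus. It is again essential, because a finite covering of tori is injective on $H^*(-;R)$. So, by (T2), we may assume that $Y$ is diffeomorphic to $T^{2n+1}$. Let $k\colon Y\to T^{2n+1}$ be the homeomorphism which defines $\tau_Y$, and let $E$ be the vertical tangent bundle of $Y$.

The manifold $Z=Y\times S^1$ is diffeomorphic to $T^{2n+2}$. Its symplectic form is $\om+dt\wedge d\theta$. Here $\om$ is the closed form on $Y$ induced by the form on the fiber, $t$ is the coordinate on the base of $Y$, and $\theta$ is the coordinate on $S^1$. So
$$
TZ=E\oplus\C ,
$$
where the second summand is spanned by $\partial_t$ and $\partial_\theta$.

Suppose that this form is not formally exotic. Then it is joined by nondegenerate forms to the pull-back of a linear form by a diffeomorphism $\Psi\colon Z\to T^{2n+2}$. We may assume that $\Psi$ is homotopic to $k\times\id$. We get a complex trivialization of $TZ$. As a real trivialization it is homotopic to $d\Psi$, up to a constant matrix. By (T1), as a stable topological trivialization it is homotopic to the one given by $k\times\id$, up to the same matrix.

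In this trivialization, the vector field $\partial_\theta$ along $Y=Y\times\{0\}$ is a map
$$
G\colon Y\to S^{2n+1}.
$$
Up to sign, its degree is that of the Gauss map of the hypersurface $\Psi(Y)$. We claim that this degree is zero.

Lift $\Psi$ to a diffeomorphism $Y\times\R\to T^{2n+1}\times\R$. For large $c$, let $W$ be the compact region between $\Psi(Y\times\{0\})$ and $T^{2n+1}\times\{c\}$. The half-cylinder $T^{2n+1}\times(-\infty,c]$ is obtained from $W$ by attaching an infinite collar. So $W$ is homotopy equivalent to a torus, and $\chi(W)=0$. The Gauss map of $T^{2n+1}\times\{c\}$ is constant. The Poincar\'e--Hopf theorem on $W$ now proves the claim.

By Hopf's theorem $G$ is null-homotopic. Since $U(n+1)\to S^{2n+1}$ is a fibration, the complex trivialization of $E\oplus\C$ over $Y$ is homotopic to one whose last vector is $\partial_\theta$. Hence $E$ has a complex trivialization which induces the stable topological trivialization in $\tau_Y$, up to a constant matrix. In other words, $\tau_Y$ is homotopic to a constant map. Its Chern classes and $\xi(\tau_Y)$ then vanish, which contradicts the assumption that $Y$ is essential.\qed

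\begin{remark}
The class $\xi(\tau_\phi)$ is torsion, while $\xi(\tau_Y)$ lies in a torsion-free group. This is why the obstruction survives on the finite covers needed to make the smooth structure standard. We do not know whether $X$ itself is exotic for some, or for all, admissible $n$.
\end{remark}

\end{document}
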